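\documentclass[11pt, a4paper]{amsart}

\usepackage{amsmath, amsthm, amssymb, fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\Nc}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}

\title[Positive metric entropy and mixing on K3 surfaces]{Positive metric entropy and mixing of the volume for automorphisms of K3 surfaces}
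\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the invariant volume of a K3 automorphism can have positive entropy outside of the Kummer examples. For explicit products of large powers of parabolic automorphisms, there is an invariant set of almost full volume on which the Lyapunov exponents are non-zero and the dynamics is Bernoulli, hence mixing of all orders. This set lies in the support of the measure of maximal entropy. Such automorphisms exist on every smooth surface of degree $(2,2,2)$ in $(\PP^1)^3$ with Picard number $3$.
\end{abstract}

\maketitle

\noindent
{\bf Notation.}
We write $\D(w,r)$ for a disc in $\C$. The proofs involve a large parameter $M$. The constants hidden in $\lesssim$, $\asymp$, $O(\cdot)$, and those called $c,C$, may depend on the fixed data and, unless otherwise stated, on the compact set $K$ under consideration. They never depend on $M$, on the orbit, or on the length of the piece of orbit. The threshold in the words ``for $M$ large'' does not depend on the orbit or on its length either.

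\section{Introduction}

Let $X$ be a complex K3 surface and $f$ an automorphism of $X$ with positive topological entropy. Two invariant probability measures are attached to $f$. The first is the measure of maximal entropy $\mu$, constructed by Cantat \cite{Cantat01}. It is hyperbolic and exponentially mixing \cite{DS10}. Bianchi and Dinh \cite{BD23} proved that it is exponentially mixing of all orders and satisfies the Central Limit Theorem. The second is the normalized volume $\vol$ defined by a holomorphic symplectic form $\Omega$.

By theorems of Cantat--Dupont \cite{CDup} and Filip--Tosatti \cite{FT21}, these measures are mutually singular unless $f$ is a \emph{Kummer example}, that is, unless it comes from an affine map of a torus by a finite quotient. Hence the results on $\mu$ give no information on the orbit of a point chosen at random in $X$. It is a basic problem to decide whether the chaotic behaviour of $f$ is visible for the volume, see \cite{McM02,Cantat18,Tosatti21}. Can $\vol$ have non-zero Lyapunov exponents? Can it have a mixing component? How large is the support of $\mu$?

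Rotation domains show that $\vol$ need not be ergodic. They were found by McMullen \cite{McM02} on non-projective K3 surfaces, and recently by Cao \cite{Cao26} on projective ones. In particular, the conjecture that $\supp\mu=X$ for projective $X$, see \cite{FT23,Tosatti21}, does not hold in general. In the other direction, non-zero exponents are known for \emph{random} products of automorphisms \cite{CDuj25}. To our knowledge, no single K3 automorphism other than the Kummer examples was known for which $\vol$ has positive entropy. We give such automorphisms here.

\medskip

We call \emph{twist} an automorphism $g$ of $X$ of infinite order which preserves every fibre of a genus one fibration $\pi\colon X\to\PP^1$ and acts on the smooth fibres by translations. The fibration is \emph{non-isotrivial} if its smooth fibres are not all isomorphic.

\begin{definition}\label{d:admissible}
A family $(g_j,\alpha_j)_{j\in\Z/p\Z}$ of twists $g_j$ and positive integers $\alpha_j$ is \emph{admissible} if
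\begin{enumerate}
\item[{\rm (i)}] for all $j$, the fibration $\pi_j$ of $g_j$ is non-isotrivial and distinct from $\pi_{j+1}$;
\item[{\rm (ii)}] there is no $j_0$ such that $\alpha_{j_0-j}=\alpha_j$ for all $j$.
\end{enumerate}
For $N\in\mathbb N$ we then set
\[
f_N:=g_{p-1}^{N^{\alpha_{p-1}}}\circ\dots\circ g_0^{N^{\alpha_0}}
\quad\text{ and }\quad
\alpha:=\alpha_0+\dots+\alpha_{p-1}.
\]
\end{definition}

For instance, two twists $g,h$ along distinct non-isotrivial fibrations give the maps
\begin{equation}\label{e:example}
f_N=h^{N^3}\circ g^{N^2}\circ h^N\circ g^N .
\end{equation}

\begin{theorem}\label{t:main}
Let $(g_j,\alpha_j)$ be an admissible family on a K3 surface $X$. For every large enough $N$ there is an $f_N$-invariant Borel set $\Lambda_N\subset X$, with $\vol(\Lambda_N)\to1$ as $N\to\infty$, such that:
\begin{enumerate}
\item[{\rm (i)}] almost everywhere on $\Lambda_N$, the Lyapunov exponents of $f_N$ are $\pm(\alpha+o(1))\log N$;
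\item[{\rm (ii)}] $f_N$ is Bernoulli, hence mixing of all orders, for the normalized volume on $\Lambda_N$;
\item[{\rm (iii)}] $\Lambda_N$ is contained in the support of the measure of maximal entropy of $f_N$.
\end{enumerate}
Moreover, the metric entropy $h_{\vol}(f_N)$ is positive, and $h_{\vol}(f_N)/h_{\rm top}(f_N)\to1$.
\end{theorem}

No parameter has to be excluded and no perturbation is made. The theorem applies to the standard examples of the theory.

\begin{corollary}\label{c:wehler}
Let $X\subset(\PP^1)^3$ be a smooth surface of degree $(2,2,2)$ with Picard number $3$, and let $\epsilon>0$. Then $X$ has an automorphism, which is not a Kummer example, for which $\vol$ has a Bernoulli component of positive entropy and of mass at least $1-\epsilon$. Its measure of maximal entropy is singular with respect to $\vol$, and has a support of volume at least $1-\epsilon$.
\end{corollary}

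The maps $f_N$ are holomorphic analogues of the standard map with a large parameter. They are strongly hyperbolic on most of the space, but orbits keep returning to a small region where the expanded and contracted directions can be exchanged. For the standard map this mechanism creates elliptic islands \cite{Duarte94}, and positive exponents were first obtained after a random \cite{BXY17} or a smooth \cite{BT19} perturbation. Positive entropy for the standard map itself, at all large parameters, is the main result of the recent preprint \cite{OAI26}, which prompted this work. We use no result of \cite{OAI26} and we have not compared the proofs. We claim no priority for the general plan below, which treats separately the cancellation between two expanding pieces of orbit and the expanding pieces lying between two non-expanding ones.

\subsection*{Strategy of the proof of Theorem \ref{t:main}}
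The \emph{defect} of a piece of orbit is the difference between the largest possible growth of the derivative and the actual one. Let $x_l$ be the measure of the set of points which lie on a piece of length at most $l$ whose defect is a definite fraction of its length. We prove that
\[
x_{l+1}\le Cx_l^2+\eta,
\]
where $C$ is fixed and $\eta$ is arbitrarily small when $N$ is large. So $x_l$ remains small for all $l$.

Up to a small error, a piece with a large defect is of one of two kinds. In the first, many of its points see a defect both in their past and in their future. These two events are saturated by finite-time unstable and stable tubes, respectively. They are therefore independent up to a constant, and this gives the term $Cx_l^2$, see Section \ref{s:defect}.

In the second, the piece consists of two expanding halves which cancel each other. The unstable direction of the first half is then exponentially close to the stable direction of the second. Since the halves meet through an uncontrolled part of the orbit, no transversality is available. We use instead the fact that the two fields of directions are not smooth. On a small transversal disc, the stable field is very close to a polynomial, except at a sequence of scales given by the partial sums of the $\alpha_j$. At those scales one sees a meromorphic function, which is not a polynomial because the fibrations are non-isotrivial. The scales of the unstable field are given by the $\alpha_j$ read backwards, and by Definition \ref{d:admissible}(ii) the two sequences cannot match. This makes cancellations exponentially rare, see Section \ref{s:cancel}.

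We borrow several classical tools: most contracted directions \cite{BC91}, hyperbolic times \cite{Alves00}, standard pairs \cite{Dolgopyat04}, and the description of twists in Betti coordinates, see \cite{CDuj21}. The use of the lack of smoothness of invariant foliations as an invariant goes back to Anosov, see \cite{HK90}.

\section{Products of large twists}\label{s:twists}

We fix an admissible family. It is convenient to set
\[
M:=N^{1/100},\qquad A:=100\max_j\alpha_j,\qquad T:=100\alpha .
\]
Let $Y:=X\times\Z/p\Z$, and let $\nu$ be the product of $\vol$ with the uniform probability. The map $F(x,j):=(g_j^{N^{\alpha_j}}(x),j+1)$ preserves $\nu$, and $F^p=f_N$ on $X\times\{0\}$. Put
\[
a(x,j):=100\alpha_j,\qquad u^+(x,j):=\pi_j(x),\qquad u^-(x,j):=\pi_{j-1}(x).
\]
Thus $u^-\circ F=u^+$, and near $y$ the map $F$ is the power of order $n=M^{a(y)}$ of a twist. Along the orbit of a point $y$ we write $y_k:=F^k(y)$ and $a_k:=a(y_k)\in[100,A]$, and we define $t_k$ by $t_0=0$ and $t_{k+1}-t_k=a_k$. The map $F^{-1}$ has the same form as $F$, with $u^+$ and $u^-$ exchanged. So every statement below has a backward version.

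Fix a Hermitian metric on $X$ with $|\Omega|=1$. A \emph{chart at $y$} is a holomorphic embedding $\psi$ of the unit ball of $\C^2$ such that $\psi(0)=y$, $\psi^*\Omega=dz_1\wedge dz_2$, and $\|(D\psi)^{\pm1}\|\le2$. After scaling the metric and $\Omega$, every unitary frame $(v,e)$ with $\Omega(v,e)=1$ is the derivative at $0$ of a chart, which extends with the same bounds to the ball of radius $2$. Unless otherwise stated, charts have a unitary derivative at $0$.

Let $g$ be a twist along $\pi$, and $u$ the coordinate on a small disc of regular values of $\pi$. The flow of the Hamiltonian field of $u\circ\pi$, started from a local section, gives \emph{angle coordinates} $(\zeta,u)$. Here $\zeta\in\C$ is defined modulo a lattice $\Z\omega_1(u)+\Z\omega_2(u)$, and
\[
\Omega=d\zeta\wedge du,\qquad g(\zeta,u)=(\zeta+\tau(u),u),
\]
with $\omega_1,\omega_2,\tau$ holomorphic. In particular $F^*\Omega=\Omega$.

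\begin{lemma}\label{l:crude}
There is a $1$-Lipschitz function $\delta\colon Y\to[0,1/2]$, independent of $M$ and with $\log\delta$ integrable, such that the following holds with $\chi:=-\log_M\delta$ and $b:=a+\chi$. In any charts at $y$ and $F(y)$, the maps $F$ and $F^{-1}$ send the ball of radius $M^{-b(y)}$ into the unit ball. Hence, in these charts,
\begin{equation}\label{e:crude}
\|DF(0)\|\le M^{b(y)}\quad\text{ and }\quad |F(z)-DF(0)z|\le2M^{2b(y)}|z|^2\quad\text{ for }|z|<M^{-b(y)}.
\end{equation}
\end{lemma}

\begin{proof}
Let $g,\pi$ be as above and $r(x)$ the distance from $\pi(x)$ to the critical values. By the {\L}ojasiewicz inequality, $|d\pi|$ is bounded below by a constant times a power of $r$. Let $V$ be the Hamiltonian field of a local coordinate $u$ of $\PP^1$, and $V'$ the field orthogonal to $V$ with $du(V')=1$. In the frame $(V,V')$ the matrix of $Dg$ is triangular and unipotent, and its entries are bounded by a constant times a negative power of $r$. Since $r\circ g=r$, we get $\|Dg^{\pm n}\|\lesssim nr^{-q}$ for some $q\geq1$. It suffices to take $\delta:=cr^q$ on the corresponding component of $Y$, with $c$ small. The Schwarz lemma gives \eqref{e:crude}.
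\end{proof}

We write $\chi_k:=\chi(y_k)$ and $b_k:=b(y_k)$, and we discard the null set of orbits on which $\chi$ takes an infinite value. Note that $\int\chi\,d\nu\to0$ as $M\to\infty$.

\medskip

Two functions describe the geometry of a large twist. Write $\tau=\beta_1\omega_1+\beta_2\omega_2$ with $\beta=(\beta_1,\beta_2)$ real, and define the \emph{shear}
\[
s:=\tau'-\beta_1\omega_1'-\beta_2\omega_2'.
\]
As $\omega_1d\beta_1+\omega_2d\beta_2=s\,du$, the map $\beta$ is a local diffeomorphism where $s\neq0$. Next, write $u^+=U(\zeta,u)$ in angle coordinates for the fibration $u^-$, and set $P:=\partial_uU/\partial_\zeta U$. This meromorphic function satisfies
\begin{equation}\label{e:P}
du^+=\partial_\zeta U\cdot(d\zeta+P\,du)\quad\text{ and }\quad P(\zeta+\omega(u),u)=P(\zeta,u)-\omega'(u)
\end{equation}
for every period $\omega$. A change of section adds to $P$ a function of $u$. So the derivative $\partial_\zeta^AP$ of order $A$ depends only on the point of $Y$.

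Let $Y^\circ$ be the set of points at which $u^+$ and $u^-$ take finite regular values with non-zero shear, $du^+\wedge du^-\ne0$, and $\partial^A_\zeta P\ne0$, the last condition being also required with $u^+$ and $u^-$ exchanged. The pair $(u^-,u^+)$ is a system of local coordinates on $Y^\circ$.

\begin{lemma}\label{l:full}
The open set $Y^\circ$ has full measure.
\end{lemma}

\begin{proof}
By analyticity, it is enough to see that $s$ and $\partial^A_\zeta P$ do not vanish identically. If $s\equiv0$, then $\beta\in\R^2/\Z^2$ is locally constant, hence fixed by the monodromy. For a non-isotrivial fibration the monodromy group has finite index in ${\rm SL}_2(\Z)$. So $\beta$ is a torsion point and the twist has finite order, a contradiction. If $\partial_\zeta^AP\equiv0$, then $P$ is a polynomial in $\zeta$. By \eqref{e:P} it is affine, with slope $-\omega_1'/\omega_1=-\omega_2'/\omega_2$. Then $\omega_1/\omega_2$ is constant and the fibration is isotrivial.
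\end{proof}

A tangent vector $v$ at a point of $Y^\circ$ is called \emph{unstable} if $|du^-(v)|\le|du^+(v)|$.

\begin{lemma}\label{l:step}
Let $K\subset Y^\circ$ be compact and $M$ large. Assume that $y,F(y)\in K$, with coordinates $(x_0,u_0)$ and $(u_0,x_0')$, and set $n:=M^{a(y)}$.
\begin{enumerate}
\item[{\rm (i)}] There is a holomorphic function $\phi(x,x')$ on $\D(x_0,c)\times\D(x_0',c)$, with $\phi(x_0,x_0')=u_0$ and $|\partial_x\phi|\asymp|\partial_{x'}\phi|\asymp1/n$, such that $F$ sends the point $(x,\phi(x,x'))$ near $y$ to the point $(\phi(x,x'),x')$ near $F(y)$.
\item[{\rm (ii)}] Let $v\in T_yY$ and $v':=DF(v)$. If $v$ is unstable, then $|v'|\asymp n|v|$ and $|du^-(v')|\lesssim|v'|/n$; in particular $v'$ is unstable. If $v'$ is not unstable, then $|v|\asymp n|v'|$ and $|du^+(v)|\lesssim|v|/n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lift $y$ and $F(y)$ to bounded values of the angle $\zeta$. Between these lifts, $F$ is $(\zeta,u)\mapsto(\zeta+\theta(u),u)$, where $\theta=n\tau-k_1\omega_1-k_2\omega_2$ and the integers $k_i$ equal $n\beta_i(u_0)+O(1)$. Hence
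\begin{equation}\label{e:theta}
\theta'(u)=n\big(s(u_0)+O(|u-u_0|+1/n)\big).
\end{equation}
Write the angle as $\zeta_0(x,u)$ near $y$ and as $\zeta_1(u,x')$ near $F(y)$. We have $|\partial_x\zeta_0|\asymp|\partial_{x'}\zeta_1|\asymp1$. By \eqref{e:theta}, the equation $\theta(u)=\zeta_1(u,x')-\zeta_0(x,u)$ can be solved for $u$ by the contraction principle, and this gives (i). Assertion (ii) follows from the identity
$du^+(v)=du^-(v')=\partial_x\phi\cdot du^-(v)+\partial_{x'}\phi\cdot du^+(v')$.
\end{proof}

During a bounded time, the dynamics is close to a Markov chain. Let $\Pi\varphi(x,j)$ be the Haar average of $\varphi(\cdot,j+1)$ on the fibre of $\pi_j$ through $x$.

\begin{lemma}\label{l:chain}
For all bounded measurable functions $\varphi_0,\dots,\varphi_m$ on $Y$ we have
\[
\lim_{M\to\infty}\int\prod_{k=0}^m\varphi_k\circ F^k\,d\nu=\int\varphi_0\,\Pi\big(\varphi_1\,\Pi(\varphi_2\cdots\Pi\varphi_m)\big)\,d\nu .
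\]
Moreover, on each component of $Y$, the function $\Pi^{pj}\varphi_0$ converges in $L^2$ to the mean of $\varphi_0$ on that component as $j\to\infty$.
\end{lemma}

\begin{proof}
Since $F$ preserves $\nu$, we can assume that the $\varphi_k$ are continuous with compact support in $Y^\circ$. Denote by $\Phi$ and $H$ the two integrands. Fix $C$, and consider the $C$-Lipschitz holomorphic discs $W\colon\D(0,1)\to Y$ with $|(u^+\circ W)'(0)|\ge1/C$. We claim that
\begin{equation}\label{e:chain}
\lim_{r\to0}\ \limsup_{M\to\infty}\ \sup_W\Big|\frac1{\pi r^2}\int_{\D(0,r)}\Phi\circ W-H(W(0))\Big|=0 .
\end{equation}
The first assertion follows by integrating \eqref{e:chain} over discs on which $u^-$ is constant.

We argue by induction on $m$, the case $m=0$ being clear. Let $K\subset Y^\circ$ be a compact neighbourhood of the supports. If $W(0)\notin K$ and $r$ is small, both terms vanish, without any condition on $(u^+\circ W)'$. So assume $W(0)\in K$. Write $\Phi=\varphi_0\cdot\Phi_1\circ F$ and $H=\varphi_0\,\Pi H_1$, and let $n$ be the order of the twist. For $|w_0|<r$, the disc $w\mapsto F(W(w_0+w/n))$ is $C'$-Lipschitz by Lemma \ref{l:crude}. If its centre is in $K$, it satisfies the condition on the derivative with the constant $C'$, by Lemma \ref{l:step}(i). We average over the discs $\D(w_0,r'/n)$, with $r'$ arbitrarily small. By induction, we can then replace $\Phi_1$ by $H_1$ in \eqref{e:chain}. In the real coordinates given by the basis $(\omega_1,\omega_2)$, the angle of $F(W(w))$ is that of $W(w)$ plus $n\beta(u^+(W(w)))$, and $\beta\circ u^+\circ W$ is a diffeomorphism on $\D(0,r)$. Approximate $H_1$ by trigonometric polynomials in the angle. The Riemann--Lebesgue lemma, which is uniform on our normal family of discs, allows us to replace $H_1\circ F$ by $\Pi H_1$. This proves \eqref{e:chain}.

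On a component of $Y$, the operator $\Pi^p$ is a product of orthogonal projections, namely the conditional expectations with respect to the $\pi_j$. By Halperin's theorem \cite{Halperin62}, its powers converge strongly to the projection onto the intersection of their ranges. A function of $\pi_0$ which is almost everywhere a function of $\pi_1$ is locally constant on the connected set where $(\pi_0,\pi_1)$ is a local biholomorphism. So this intersection consists of the constants.
\end{proof}

\section{The defect of expansion}\label{s:defect}

\subsection{Slow intervals and failures}
For $y\in Y$ and integers $i\le j$, set
\[
d(i,j):=\log_M\|DF^{j-i}(y_i)\|\quad\text{ and }\quad D(i,j):=\sum_{i\le k<j}(a_k+2\chi_k)-d(i,j).
\]
We call $D$ the \emph{defect}. A matrix of determinant one has the same norm as its inverse, so $d$ is a pseudo-distance on $\Z$, with $d(k,k+1)\le b_k$. It follows that $D$ is superadditive, that it increases with the interval, and that $D(i,j)\ge\sum_{i\le k<j}\chi_k$. Adding the step $[k,k+1]$ at one end of an interval increases $D$ by at most $2A+3\chi_k$. By Lemma \ref{l:step}(ii),
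\begin{equation}\label{e:short}
D(i,j)\lesssim(j-i)/\log M\quad\text{ if }y_i,\dots,y_j\text{ lie in a compact set }K\subset Y^\circ .
\end{equation}

\begin{definition}\label{d:slow}
Fix $0<\epsilon\le1/3$ and an integer $L\ge6A/\epsilon$. An interval $[i,j]$ is \emph{slow} for $y$ if $j-i\ge L$ and $D(i,j)\ge50(j-i)$. We denote by $S_l$ the set of $y$ for which $0$ belongs to a slow interval of length at most $l$. For $\kappa\in\{1/2,1\}$, the set of \emph{forward failures} is
\[
E_l^+(\kappa):=\big\{y\colon D(0,m)+\chi_m>\epsilon m+\kappa\ \text{ for some }0\le m\le l\big\}.
\]
The set $E^-_l(\kappa)$ is defined in the same way with $D(-m,0)+\chi_{-m-1}$.
\end{definition}

Put $\Theta(y):=D(0,AL)$. We have $\chi\le\Theta\le A^2L+2\sum_{0\le k<AL}\chi_k$. Together with \eqref{e:short} and Lemma \ref{l:full}, this shows that $\int\Theta\,d\nu\to0$ as $M\to\infty$, for fixed $L$.

\begin{lemma}\label{l:maximal}
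For $M$ large and every $l$, we have
\[
\nu\big(E_l^\pm(1/2)\big)\le\frac2\epsilon\Big(4\int\Theta\,d\nu+A\,\nu(S_l)\Big).
\]
\end{lemma}

\begin{proof}
We show that, for $m\le l$,
\begin{equation}\label{e:determ}
D(0,m)\le\frac{3Am}L+\sum_{0\le k<m}(4\Theta+A\one_{S_l})(y_k).
\end{equation}
On $E_l^+(1/2)$, some Birkhoff average of $4\Theta+A\one_{S_l}$ then exceeds $\epsilon/2$, and the lemma follows from the maximal ergodic inequality and from the symmetry in time.

We can assume that $m\geq L$. Choose a unit vector $v$ such that $v_k:=DF^k(v)$ satisfies $|v_k|\ge1/(2k)$ for all $k\ge1$. This is possible, because the $k$-th condition excludes a proportion at most $1/(4k^2)$ of the unit sphere. In unitary frames whose first vector is parallel to $v_k$, the matrices of $DF$ are triangular. Multiplying them, we find
\begin{equation}\label{e:triang}
\|DF^{j-i}(y_i)\|\le\max\Big(\frac{|v_j|}{|v_i|},\frac{|v_i|}{|v_j|}\Big)+|v_i||v_j|\sum_{i\le k<j}\frac{M^{b_k}}{|v_k||v_{k+1}|}.
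\end{equation}
Set $h_k:=\log_M|v_k|$. We cut $[0,m]$ into successive pieces $[i,j]$, starting from $i=0$. If $i+L\le m$, we let $j$ be a point where $h$ attains its minimum on $[i+L,m]$. Otherwise we take $j=m$. There are at most $2m/L$ pieces. On the first one $h\ge h_i-\log_M(2(j-i))$, and on the others $h\ge h_i$. For $M$ large, \eqref{e:triang} gives on every piece
\begin{equation}\label{e:piece}
d(i,j)\le h_j-h_i+A+\sum_{i\le k<j}\chi_k+\frac{j-i}L .
\end{equation}
Since $d(0,m)\ge h_m$, we deduce that $D(0,m)\le\sum D(i,j)+3Am/L+\sum_{k<m}\chi_k$, the first sum being over the pieces.

If $j-i\le AL$, then $D(i,j)\le\Theta(y_i)$. If $j-i>AL$, we use that $h_j\le h_{i+L}\le h_i+AL+\sum_{i\le k<j}\chi_k$. By \eqref{e:piece} we get $D(i,j)\ge97(j-i)$, so the piece is slow. Its defect is thus at most $\sum_{i\le k<j}(A\one_{S_l}+2\chi)(y_k)$. This proves \eqref{e:determ}.
\end{proof}

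\subsection{Independence of forward and backward failures}
We first build stable discs in finite time. We set $A':=2A+3$.

\begin{lemma}\label{l:tube}
There is a constant $B$, depending only on $A$, with the following property for $M$ large. Assume that $m\ge A'$ and $D(0,k)\le k+A'$ for all $0\le k\le m$. Set $\rho:=M^{-B}$ and $r_m:=\rho M^{-1.7t_m}$. In a suitable chart at $y$ there is a holomorphic graph $\gamma=\{z_1=\psi(z_2),\ |z_2|<\rho/2\}$ through $y$, with $|\psi'|\le1/M$, such that
\begin{enumerate}
\item[{\rm (i)}] $\dist(F^kz,y_k)\le M^{B-0.9t_k}\dist(z,y)$ for all $z\in\gamma$ and $k\le m$.
\end{enumerate}
Moreover, if $\dist(z,y)\le\rho/100$ and $\dist(z,\gamma)\le r_m/100$, then
\begin{enumerate}
\item[{\rm (ii)}] $\dist(F^kz,y_k)\le M^{-2k-2}$ for $k\le m$, and $\|DF^m(z)\|\lesssim\|DF^m(y)\|$;
\item[{\rm (iii)}] every $z'$ with $\dist(F^kz',F^kz)\le\rho^2M^{-0.9t_k}$ for all $k\le m$ satisfies $\dist(z',\gamma)\le4r_m$.
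\end{enumerate}
\end{lemma}

\begin{proof}
In this proof, $C$ depends only on $A$. Put $J_k:=DF^k(y)$. Since $k\le t_k/100$, we have
\[
M^{0.99t_k-A'}\le\|J_k\|\le M^{1.01t_k+A'}\quad(k\le m),\qquad b_k\le0.01t_k+C\quad(k<m).
\]
The sine of the angle between the most contracted directions of $J_k$ and $J_{k+1}$ is at most $M^{b_k}/(\|J_k\|\|J_{k+1}\|)\le M^{C-1.97t_k}$. Let $(v,e)$ be a unitary frame with $\Omega(v,e)=1$ such that $e$ is most contracted by $J_m$. Summing these angles, we obtain for $v_k:=J_kv$ and $e_k:=J_ke$ that
\[
|v_k|\le M^{C+1.01t_k},\qquad|e_k|\le M^{C-0.96t_k},\qquad\Omega(v_k,e_k)=1 .
\]
In a chart at $y_k$, write a point as $\rho\,(M^{-1.7t_k}\xi\,v_k+\eta\,e_k)$. For $|\xi|,|\eta|\le2$ its norm is at most $\rho M^{C-0.69t_k}$, so the non-linear term in \eqref{e:crude} is at most $\rho^2M^{C-1.36t_k}$. The $\xi$ and $\eta$ components of this term at time $k+1$ are at most $\rho M^{C-0.62t_k}$ and $\rho M^{C-0.35t_k}$. Hence, if $B$ is large, the map $F$ is given on the unit bidisc by
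\begin{equation}\label{e:normal}
(\xi,\eta)\mapsto(M^{1.7a_k}\xi,\eta)+\mathcal R_k(\xi,\eta),\qquad\mathcal R_k(0)=0,\quad\|\mathcal R_k\|_{\mathcal C^1}\le\varepsilon_k:=M^{-0.3t_k-2}.
\end{equation}
The sum of the $\varepsilon_k$ is $O(M^{-2})$, so $\eta$ is almost constant along an orbit which stays in the bidiscs.

Pull back the disc $\{\xi=0\}$ from time $m$. The contraction principle gives graphs $\xi=\psi_k(\eta)$ through $0$, over discs of radius at least $1/2$, with $|\psi_k'|\le\varepsilon_k$, each being mapped into the next. Let $\gamma$ be the graph at time $0$. Along the orbit of a point of $\gamma$ we have $|\eta_k|\le2|\eta_0|$ and $|\xi_k|\le\varepsilon_k|\eta_k|$. This gives (i).

By \eqref{e:normal}, as long as an orbit with $|\eta_0|\le1/4$ stays in the bidiscs, the quantity $\Delta_k:=|\xi_k-\psi_k(\eta_k)|$ equals $M^{1.7t_k}\Delta_0$ up to a factor $2$. So the orbit of the point $z$ stays there until time $m$, with $\Delta_k\le1/10$. This gives the first part of (ii). The composition of the maps \eqref{e:normal} has derivative at most $2M^{1.7t_m}$. Hence $\|DF^m(z)\|\lesssim|v_m|+M^{1.7t_m}|e_m|$. Now $|v_m|=|e_m|^{-1}=\|J_m\|\ge M^{0.85t_m}$ because $m\ge A'$, and (ii) follows.

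In (iii), the coordinates $\xi_k$ of the two orbits differ by at most $2\rho M^{0.8t_k}|e_k|\le1/10$, and $|\eta_0(z')|\le1/4$. By induction, the orbit of $z'$ stays in the bidiscs and has $\Delta_m\le1$. Thus $\Delta_0(z')\le2M^{-1.7t_m}$, which is (iii).
\end{proof}

Fix an integer $k_0>B+A'$, depending only on $A$. For a compact set $K\subset Y^\circ$, put
\[
K^*:=\{y\colon y_k\in K\text{ for }|k|\le2k_0\}
\quad\text{ and }\quad
G_l:=K^*\cap F^{-k_0}(E_l^+(1))\cap F^{k_0}(E_l^-(1)).
\]

\begin{proposition}\label{p:indep}
There is a constant $C_K$ such that, for $M$ large and every $l$,
\[
\nu(G_l)\le C_K\,\nu\big(E_l^+(1/2)\big)\,\nu\big(E_l^-(1/2)\big).
\]
\end{proposition}

\begin{proof}
{\bf Step 1: failure is stable.}
Take $y\in G_l$. In this step, times are counted from $y_{k_0}$. Let $m\le l$ be the first time with $D(0,m)+\chi_m>\epsilon m+1$. By \eqref{e:short} we have $m>k_0$. We also have
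\[
D(0,m)\le D(0,m-1)+2A+3\chi_{m-1}\le m+A'.
\]
So Lemma \ref{l:tube} applies at $y_{k_0}$ and gives a disc $\gamma_y$. Let $z$ be as in part (ii) of that lemma. The function $\delta$ is $1$-Lipschitz, and $\chi_k\le k+1$ for $k<m$. Hence, when $y_{k_0}$ is replaced by $z$, the sum $\sum_{k<m}\chi_k$ decreases by at most $o(1)$ as $M\to\infty$, uniformly in $m$. By (ii), the same holds for $D(0,m)$. The new value of $\chi_m$ is at least $\min(\chi_m,2m+2)-o(1)$. Therefore $z\in E_l^+(1/2)$.

\medskip\noindent
{\bf Step 2: tubes of fixed length.}
By Lemma \ref{l:tube}(i), a tangent vector $e$ of $\gamma_y$ at $y_{k_0}$ is contracted by $DF^{k_0}$. By Lemma \ref{l:step}(ii), the vector $DF(e)$ is not unstable, and $|du^+(e)|\lesssim|e|/M$. So $\gamma_y$ contains a \emph{vertical graph} through $y_{k_0}$ of radius $c\rho$, that is, a graph $u^+=\psi(u^-)$ with $|\psi'|\le1$ over a disc of this radius.

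In the setting of Lemma \ref{l:step}, consider a vertical graph $\psi$ of radius $r$ through the image point. The equation $u=\phi(x,\psi(u))$ defines a vertical graph $u=\tilde\psi(x)$ of radius $c\min(1,nr)$ and slope $O(1/n)$. The map $F$ sends it into the former graph and contracts it by a factor $\asymp1/n$. Moreover, for fixed $x$, the function $u\mapsto x'-\psi(u)$, where $(u,x')=F(x,u)$, vanishes at $\tilde\psi(x)$ and has derivative $\asymp n$. Hence $|x'-\psi(u)|\asymp n|u-\tilde\psi(x)|$ when $|u-\tilde\psi(x)|\le c\min(r,1/n)$.

We apply this $k_0$ times. Set $t:=t_{k_0}>100B$, times being now counted from $y$. We get a vertical graph $\Gamma_y=\{u=\psi_y(x)\}$ through $y$, of slope $O(1/M)$, whose radius $c_K$ depends only on $K$. Its image by $F^{k_0}$ lies in $\gamma_y$ and has diameter $O(M^{-t})$, and
\begin{equation}\label{e:width}
\dist(F^{k_0}(x,u),\gamma_y)\asymp M^t|u-\psi_y(x)|\quad\text{ when }\quad|u-\psi_y(x)|\le\rho M^{-t-1}.
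\end{equation}
Cover $K$ by finitely many bidiscs $\mathcal B=\mathcal B'\times\mathcal B''$ of radius $c_K/10$ in the coordinates $(x,u)=(u^-,u^+)$, and fix one of them. For $y\in G_l\cap\mathcal B$, set $w_y:=r_mM^{-t}$ and
\[
\Nc_y(\kappa):=\{(x,u)\colon x\in\mathcal B',\ |u-\psi_y(x)|<\kappa w_y\}.
\]
The width $w_y$ is a decreasing function of $m$ alone. For $c$ small, the points of $F^{k_0}(\Nc_y(2c))$ satisfy the hypotheses of Lemma \ref{l:tube}(ii). By Step 1, they belong to $E_l^+(1/2)$.

\medskip\noindent
{\bf Step 3: covering.}
Assume that $\Nc_y(c)$ meets $\Nc_{y'}(c)$ and that $w_{y'}\le w_y$, so that $y'$ does not fail before $y$. Then $\Gamma_{y'}$ contains a point $z$ of $\Nc_y(2c)$. Let $z'$ be any point of $\Gamma_{y'}$. By Lemma \ref{l:tube}(i) for $\gamma_{y'}$, and since $t>100B$, the points $F^{k_0}z$ and $F^{k_0}z'$ satisfy the hypothesis of Lemma \ref{l:tube}(iii) for $\gamma_y$. Hence $\dist(F^{k_0}z',\gamma_y)\le4r_m$. As $r_m\le\rho M^{-100}$, it follows from \eqref{e:width} and from connectedness that the part of $\Gamma_{y'}$ over $\mathcal B'$ lies in $\Nc_y(C)$. In particular $y'\in\Nc_y(C)$.

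Select a maximal family of disjoint tubes $\Nc_y(c)$, by decreasing width. Their widths $w_i$ satisfy $\sum w_i^2\lesssim\nu(E_l^+(1/2))$, and the enlarged tubes $\Nc_y(C)$ cover $G_l\cap\mathcal B$. The backward construction covers the same set by horizontal tubes, with widths $w_j'$ such that $\sum w_j'^2\lesssim\nu(E_l^-(1/2))$. A vertical and a horizontal tube meet in a set of measure $\lesssim w_i^2w_j'^2$. We conclude by summing over $i$, $j$, and the bidiscs.
\end{proof}

\section{Cancellations are exponentially rare}\label{s:cancel}

This section is devoted to the following estimate. It is important that $\epsilon_0$ does not depend on $K$.

\begin{proposition}\label{p:cancel}
There is $\epsilon_0>0$, depending only on the $\alpha_j$, such that the following holds for every compact set $K\subset Y^\circ$ and $M$ large. Let $l=l_-+l_+\ge1/\epsilon_0$ with $l_\pm\ge0$. Let $V(l_-,l_+)$ be the set of $y$ such that
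\[
D(-l_-,0)\le\epsilon_0l,\qquad D(0,l_+)\le\epsilon_0l,\qquad D(-l_-,l_+)\ge50\,l,
\]
and $y_k\notin K$ for at most $\epsilon_0l$ indices $k\in[-l_-,l_+]$. Then $\nu(V(l_-,l_+))\le2^{-l}$.
\end{proposition}

\subsection{The stable direction at small scales}
On $V(l_-,l_+)$ we have
\[
d(-l_-,0)+d(0,l_+)-d(-l_-,l_+)\ge48\,l .
\]
By the triangle inequality, $d(-l_-,0)$ and $d(0,l_+)$ are at least $24\,l$. Let $e^\pm$ be unit vectors most contracted by $DF^{\pm l_\pm}(y)$. Applying $DF^l$ to $DF^{-l_-}(e^-)$, we see that the sine of the angle between $e^+$ and $e^-$ is at most $M^{-48l}$.

Cover $Y$ by finitely many charts, and add the charts obtained by $(z_1,z_2)\mapsto(z_2,-z_1)$. In one of them, $e^+$ is parallel to $(\sigma^+,1)$ with $|\sigma^+|\le1$. Then $e^-$ is parallel to $(\sigma^-,1)$, with
\begin{equation}\label{e:tangent}
|\sigma^+-\sigma^-|\lesssim M^{-48l}.
\end{equation}
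Fix a chart and a line $\{z_2={\rm const}\}$, with coordinate $w=z_1$. Let $\Zc$ be the set of points of $V(l_-,l_+)$ on this line for which $|\sigma^+|\le1$. By Fubini's theorem, it is enough to bound the area of $\Zc$.

At time $0$ we use translates of the fixed chart, and we measure vectors in it. For $w\in\Zc$ set
\[
v_k:=DF^k(\partial/\partial z_1),\qquad h_k:=\log_M|v_k|,\qquad\lambda_k:=a_k+2\chi_k-(h_{k+1}-h_k).
\]
Then $\lambda_k\ge\chi_k$ and $|h_{k+1}-h_k-a_k|\le\lambda_k$. As $v_0$ makes a definite angle with $e^+$, we have $h_{l_+}\ge23\,l$ and $\sum_{0\le k<l_+}\lambda_k\le2\epsilon_0l$.

\begin{definition}
A time $k$ is \emph{tame} for $w$ if $1\le k\le l_+-3$, the points $y_{k-1},\dots,y_{k+3}$ of the orbit of $w$ are in $K$, and
\[
\lambda_i+\dots+\lambda_{j-1}\le\frac{j-i}{10p}\quad\text{ whenever }\quad0\le i\le k\le j\le l_+ .
\]
\end{definition}

At a tame time $|v_k|>|v_{k-1}|$, so $v_k$ is unstable by Lemma \ref{l:step}(ii).

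\begin{lemma}\label{l:local}
Let $k$ be tame for $w_0\in\Zc$, and let $\Zc_k$ be the set of $w\in\Zc$ for which $k$ is tame. Set $R_j:=1/|v_j(w_0)|$.
\begin{enumerate}
\item[{\rm (i)}] If $MR_{k+1}\le r\le M^{-4}R_k$, there is a polynomial $Q$ of degree less than $A$ such that
\[
\sigma^+(w)=Q(w)+O(r^2/M)\quad\text{ on }\Zc_k\cap\D(w_0,r).
\]
\item[{\rm (ii)}] If $r=R_{k+1}$, there are a polynomial $Q$ of degree less than $A$ and $\varkappa\in\C$ with $|\varkappa|\asymp1/r$ such that
\[
\sigma^+(w)=Q(w)-\varkappa^{-2}P\big(\zeta_0+\varkappa(w-w_0),u_0\big)+O(r^2/M)\quad\text{ on }\Zc_k\cap\D(w_0,cr).
\]
Here $(\zeta_0,u_0)$ are bounded angle coordinates of $F^{k+1}(w_0)\in K$ for the fibration $u^-$.
\end{enumerate}
\end{lemma}

\begin{proof}
We assume that $w_0=0$, and a prime denotes the derivative in $z_1$. For a function $\varphi$ defined near a piece of our line, let $\sigma[\varphi]:=-\partial_{z_2}\varphi/\varphi'$ be the slope of $\ker d\varphi$. We have
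\begin{equation}\label{e:slope}
\sigma[\varphi]-\sigma[\tilde\varphi]=\frac{d\varphi\wedge d\tilde\varphi/\Omega}{\varphi'\,\tilde\varphi'} .
\end{equation}

\noindent
{\bf Step 1: up to time $k$.}
Here all the quantities refer to the orbit of $w_0$. Put $b(i,j):=b_i+\dots+b_{j-1}$. Since $k$ is tame, $b_j\le A+(k-j)/10$ for $j<k$, and
\begin{equation}\label{e:tame}
M^{b(i,j)-(k-i)/10}\le|v_j|/|v_i|\le M^{b(i,j)}\quad\text{ for }0\le i\le j\le k.
\end{equation}
The radii $\varrho_j:=R_kM^{b(j,k)-(k-j)-1}$ decrease with $j$, and $\varrho_j|v_j|\le M^{-1-0.9(k-j)}$. Let $z^{(j)}(w)$ be the point $F^j(w)$, read in a chart at $y_j$ whose first axis is parallel to $v_j$. We claim that it is well defined for $|w|\le\varrho_j$, and that
\begin{equation}\label{e:linear}
|z^{(j)}(w)-wv_j|\le M^{-1/2}|w||v_j|.
\end{equation}
Assume this for all $i<j$, and take $|w|\le\varrho_j$. Then $|z^{(i)}(w)|\le2\varrho_{i+1}|v_i|\le2M^{-0.9-b_i}$, so \eqref{e:crude} applies. Adding up the non-linear terms and using \eqref{e:tame}, we get
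\[
\frac{|z^{(j)}(w)-wv_j|}{|w||v_j|}\le\sum_{i<j}\frac{8M^{b(i+1,j)+2b_i}|w||v_i|^2}{|v_j|}\le8|w||v_j|\sum_{i<j}M^{-b(i+1,j)+(k-i)/5}\le16M^{-0.8}.
\]
This proves the claim.

Let $\xi_j$ be the first coordinate of $F^j$ in the chart at $y_j$. By \eqref{e:linear} and Cauchy's estimate, $|\xi_j'|\asymp|v_j|$ on $\D(0,\varrho_j/2)$. As $F$ preserves $\Omega$, \eqref{e:slope} gives
\[
|\sigma[\xi_{j+1}]-\sigma[\xi_j]|\lesssim\frac{M^{b_j}}{|v_j||v_{j+1}|}\le M^{2b(j,k)}R_k^2\quad\text{ on }\D(0,\varrho_{j+1}/2).
\]
We have $\sigma[\xi_0]=0$. So, on $\D(0,\varrho_k/4)$, the derivative of order $A$ of $\sigma[\xi_k]$ is bounded by a constant times
\begin{equation}\label{e:derivative}
\sum_{j<k}M^{2b(j,k)}R_k^2\varrho_{j+1}^{-A}=R_k^{2-A}\sum_{j<k}M^{2b_j-(A-2)b(j+1,k)+A(k-j)}\lesssim R_k^{2-A}M^{3A+1}.
\end{equation}

\noindent
{\bf Step 2: the twist at time $k$.}
Let $n:=M^{a_k}$, and let $\zeta,u$ be the angle coordinates of $F^k$ for the fibration $u^+$. With $\theta$ as in \eqref{e:theta}, put $Z:=\zeta+\theta(u)$. Then $(Z,u)$ are angle coordinates of $F^{k+1}$ for the fibration $u^-$. They are holomorphic near $\D(0,\varrho_k/2)$, the value $\zeta_0:=Z(0)$ is bounded, and $dZ\wedge du=\Omega$. Since $v_k$ is unstable, \eqref{e:linear} and \eqref{e:theta} show that on this disc
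\[
|u'|\asymp1/R_k\quad\text{ and }\quad|Z'|\asymp n/R_k\asymp1/R_{k+1}.
\]
By \eqref{e:slope} we have $|\sigma[Z]-\sigma[\xi_k]|\lesssim R_k^2$ there. Hence the bound \eqref{e:derivative} also holds for $\sigma[Z]$. Let $Q$ be its Taylor polynomial of degree $A-1$. For $|w|\le r\le M^{-4}R_k$ we obtain, as $A\ge100$,
\begin{equation}\label{e:taylor}
|\sigma[Z]-Q|\lesssim r^2(r/R_k)^{A-2}M^{3A+1}\le r^2/M.
\end{equation}
Set $\tilde u:=u^+\circ F^{k+1}$. By \eqref{e:P} and \eqref{e:slope},
\[
\sigma[\tilde u]=\sigma[Z]-\frac{P(Z,u)}{Z'\,(Z'+P(Z,u)u')} .
\]
If $w\in\Zc_k\cap\D(0,r)$, then $F^{k+1}(w)\in K$. The second identity in \eqref{e:P} gives $|P(Z,u)|\lesssim1+|Z|\lesssim1+r/R_{k+1}$. In particular $|Pu'/Z'|\lesssim M^{-4}$, and
\begin{equation}\label{e:pole}
\sigma[\tilde u]=\sigma[Z]-(1+O(1/M))\,P(Z,u)/Z'^2 .
\end{equation}

\noindent
{\bf Step 3: after time $k+1$.}
We show that, for $w\in\Zc_k\cap\D(0,r)$,
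\begin{equation}\label{e:tail}
|\sigma^+-\sigma[\tilde u]|\lesssim R_{k+1}^2/M .
\end{equation}
The quantities $v_j,b_j$ now refer to the orbit of $w$. Note that $|v_{k+1}|\asymp n|v_k|\asymp1/R_{k+1}$. Let $e_j$ be the image of $(\sigma^+,1)$ by $DF^j$. Since $\Omega(v_j,e_j)=1$, we can write $e_j=\kappa_jv_j+e_j^\perp$, where $e_j^\perp$ is orthogonal to $v_j$ and has length $1/|v_j|$. We have $|\kappa_{j+1}-\kappa_j|\le M^{b_j}/(|v_j||v_{j+1}|)$. We also have $|\kappa_{l_+}|\lesssim|v_{l_+}|^{-2}$, because $e^+$ is most contracted. As $k$ is tame for $w$,
\[
|\kappa_{k+3}||v_{k+3}|^2\lesssim\sum_{j\ge k+3}M^{-2b(k+3,j)+(j+1-k)/5}\lesssim M.
\]
So the angle between $e_{k+3}$ and $v_{k+3}$ is $\gtrsim1/M$. If $e_{k+2}$ were unstable, this angle would be $O(M^{-100})$ by Lemma \ref{l:step}(ii). Hence it is not, and the same lemma gives $|du^+(e_{k+1})|\lesssim|e_{k+1}|/M$. Thus $e_{k+1}$ makes a definite angle with the unstable vector $v_{k+1}$, and $|e_{k+1}|\asymp R_{k+1}$. Since $du^+(e_{k+1})=\tilde u'\cdot(\sigma^+-\sigma[\tilde u])$ and $|\tilde u'|\asymp1/R_{k+1}$, we get \eqref{e:tail}.

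\medskip

We now combine \eqref{e:taylor}, \eqref{e:pole}, and \eqref{e:tail}. In case (i), we have $|P/Z'^2|\lesssim rR_{k+1}\le r^2/M$. In case (ii), set $\varkappa:=Z'(0)$. On $\D(0,cr)$ we have $Z'=\varkappa(1+O(1/M))$ by Cauchy's estimate, and $u=u_0+O(1/M)$. As $P$ is holomorphic and bounded on a neighbourhood of $(\zeta_0,u_0)$ of fixed size, the lemma follows.
\end{proof}

\subsection{Comparison of the two sequences of scales}
We define $h_i^-$ and the backward tame times as above, with $F^{-1}$ and $l_-$ in place of $F$ and $l_+$. The \emph{type} of $w\in\Zc$ is the pair formed by its sets of forward and backward tame times. There are at most $2^l$ types. We say that $r$ is an \emph{unmatched scale} for $w$ if $r=M^{-h_q}$, where $q-1$ is tame, $h_q\le23\,l$, and
\begin{equation}\label{e:unmatched}
h_i^-+48\le h_q\le h^-_{i+1}-48\quad\text{ for some backward tame time }i.
\end{equation}

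\begin{lemma}\label{l:porous}
Let $r$ be an unmatched scale for $w_0$. The points of $\Zc\cap\D(w_0,cr)$ which have the same type as $w_0$ can be covered by $A$ discs of radius $CM^{-1/(2A)}r$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{l:local}(ii) to $\sigma^+$ at time $q-1$, and the backward version of Lemma \ref{l:local}(i) to $\sigma^-$ at time $i$. The error in \eqref{e:tangent} is $O(r^2/M)$. So, in the variable $\zeta=\zeta_0+\varkappa(w-w_0)$, the function $P(\zeta,u_0)$ agrees up to $O(1/M)$ with a polynomial of degree less than $A$ at all the points under consideration. Suppose that $A+1$ of these values of $\zeta$ are at mutual distances at least $M^{-1/(2A)}$. The divided difference of $P(\cdot,u_0)$ at these points is then $O(M^{-1/2})$. On the other hand, it is an average of $\partial_\zeta^AP/A!$ over their convex hull. By the definition of $Y^\circ$, it is bounded away from $0$ when $c$ is small. This is a contradiction for $M$ large.
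\end{proof}

\begin{lemma}\label{l:many}
If $\epsilon_0$ is small enough, every $w\in\Zc$ has at least $l/T$ unmatched scales, all smaller than $1$, any two of which differ by a factor at least $M^{T}$.
\end{lemma}

\begin{proof}
In this proof the constants depend only on the $\alpha_j$. The set $\mathcal T:=\{t_k\colon k\in\Z\}\subset100\,\Z$ is $T$-periodic. We claim that
\begin{equation}\label{e:chiral}
\text{for every }x\in\R\text{ there is }q\text{ such that }\dist(x-t_q,\mathcal T)\ge50.
\end{equation}
Otherwise, the multiple $x'$ of $100$ closest to $x$ satisfies $x'-\mathcal T\subset\mathcal T$. Then $\mathcal T$ is invariant under a reflection, which contradicts Definition \ref{d:admissible}(ii). The property of $q$ in \eqref{e:chiral} depends only on $q$ modulo $p$.

The union of the intervals $[i,j]$ with $\lambda_i+\dots+\lambda_{j-1}>(j-i)/(10p)$ is the union of a subfamily with overlap at most $2$. As $\sum\lambda_k\le2\epsilon_0l$ and $\epsilon_0l\ge1$, only $O(\epsilon_0l)$ times in $[0,l_++2p]$ are not tame.

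Call \emph{level} a positive multiple $H\le22\,l$ of $4T$. There are at least $5l/T$ levels. Let $k(H)$ be the first time with $h_k\ge H$. At most $2+\chi_{k-1}$ levels have $k(H)=k$. So, for all but $O(\epsilon_0l)$ levels, all the times in $[k(H)-1,k(H)+2p]$ are tame. The same holds backwards, with a time $k^-(H)$. If $\epsilon_0$ is small, at least $l/T$ levels have both properties.

Fix such a level. On these two ranges of times, $h_j$ is within distance $1$ of $x^++t_j$, and $h_i^-$ is within distance $1$ of $x^--t_{-i}$, for some $x^\pm\in\R$. Choose $q\in[k(H),k(H)+p-1]$ as in \eqref{e:chiral}, with $x=x^--x^+$. Then $H\le h_q\le H+T+2\le23\,l$. On the backward range, $h^-$ starts below $H$ and ends above $H+2T-1$, and its values are at distance at least $48$ from $h_q$. So \eqref{e:unmatched} holds. Distinct levels give values of $h_q$ at distance at least $T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:cancel}]
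Set $\kappa:=1/(8A)$ and $J:=\lceil l/T\rceil$. For each $w\in\Zc$, take $J$ scales $r$ from Lemma \ref{l:many}, and replace each of them by the power of $M^{-\kappa}$ which lies in $(M^{-2\kappa}r,M^{-\kappa}r]$. We get a list $r_1>\dots>r_J$, and there are at most $C^l$ possible lists. Let $\Zc'$ be the set of points with a given type and a given list.

By Lemma \ref{l:porous}, the intersection of $\Zc'$ with any disc of radius $r_j$ is covered by $A$ discs of radius $CM^{-2\kappa}r_j$. It is therefore covered by $CM^{-4\kappa}(r_j/r_{j+1})^2$ discs of radius $r_{j+1}$, where we set $r_{J+1}:=r_J/M$. By induction on $j$, the area of $\Zc'$ is at most $C(CM^{-4\kappa})^J$. Summing over types, lists, and charts, we get $\nu(V(l_-,l_+))\le C^lM^{-4\kappa l/T}$. This is at most $2^{-l}$ for $M$ large.
\end{proof}

\section{Positive entropy and Bernoulli property}\label{s:end}

We choose the constants in the following order. The numbers $k_0$ and $\epsilon_0$ depend only on the $\alpha_j$. Take any $0<\epsilon\le\epsilon_0/(50Ak_0)$, and then a compact set $K\subset Y^\circ$ with $\nu(Y\setminus K)\le\epsilon/2$. The integer $L$ is chosen next, and $M$ last. Let $E^\pm:=\bigcup_lE_l^\pm(1)$. These sets do not depend on $L$.

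\begin{proposition}\label{p:small}
We have $\nu(E^\pm)\to0$ as $M\to\infty$.
\end{proposition}

\begin{proof}
Set
\[
\Theta':=\max\Big(0,\ \frac1L\sum_{k=0}^{L-1}\one_{Y\setminus K}\circ F^k-\epsilon\Big).
\]
By Lemma \ref{l:chain}, on each component of $Y$ the covariance of $\one_K\circ F^i$ and $\one_K\circ F^j$ has a limit as $M\to\infty$, and this limit tends to $0$ as $j-i\to\infty$. Hence
\begin{equation}\label{e:lln}
\lim_{L\to\infty}\limsup_{M\to\infty}\int\Theta'\,d\nu=0 .
\end{equation}

Let $y\in S_{l+1}$, and let $I=[m_-,m_+]\ni0$ be a slow interval, of length $m\le l+1$. Note that $\epsilon m\ge1$. Let $i$ be the last point of $I$ with $D(m_-,i)\le\epsilon m+1$, and $j$ the first point of $I$ with $D(j,m_+)\le\epsilon m+1$. We distinguish three cases.

\medskip\noindent
{\bf Case 1:} \emph{$\sum_{k\in I}\chi_k>\epsilon m$, or $y_k\notin K$ for more than $3\epsilon m$ indices $k\in I$.}
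Extend $I$ by $L-1$ points to the left. The new interval has at most $2m$ points, and the sum of $\chi+\Theta'$ over it exceeds $\epsilon m$. By the two-sided maximal ergodic inequality, these points $y$ form a set of measure $\lesssim\epsilon^{-1}\int(\chi+\Theta')\,d\nu$.

\medskip\noindent
{\bf Case 2:} \emph{we are not in Case 1, and $j-i\ge21k_0\epsilon m$.}
For $i<k<j$, both $D(m_-,k)$ and $D(k,m_+)$ exceed $\epsilon m+1$, and both intervals have length at most $l$. So $y_k\in E_l^+(1)\cap E^-_l(1)$. The number of $k\in I$ with $y_k\in G_l$ is thus at least
\[
j-i-(4k_0+1)-(4k_0+1)\,3\epsilon m\ge\epsilon m .
\]
By the maximal inequality again, these points form a set of measure $\lesssim\epsilon^{-1}\nu(G_l)$.

\medskip\noindent
{\bf Case 3:} \emph{we are in neither of the previous cases.}
Then
\[
D(i,m_+)\le\epsilon m+1+42Ak_0\epsilon m+3\epsilon m\le\epsilon_0m,
\]
and hence $y_i\in V(i-m_-,m_+-i)$. By Proposition \ref{p:cancel}, these points form a set of measure at most $\sum_{m\ge L}(m+1)^22^{-m}$.

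\medskip

We bound $\nu(G_l)$ by Proposition \ref{p:indep} and Lemma \ref{l:maximal}. We obtain a constant $C_*$, which depends on $\epsilon$ and $K$ but not on $L$, $M$, or $l$, such that
\[
\nu(S_{l+1})\le C_*\,\nu(S_l)^2+\eta,
\quad\text{ where }\quad
\eta:=C_*\int(\chi+\Theta+\Theta')\,d\nu+\sum_{m\ge L}(m+1)^22^{-m}.
\]
By \eqref{e:lln}, the number $\eta$ is as small as we wish when $L$ is large and $M$ is large with respect to $L$. Assume that $4C_*\eta\le1$. Since $S_l$ is empty for $l<L$, we get by induction that $\nu(S_l)\le2\eta$ for all $l$. Lemma \ref{l:maximal} gives the result.
\end{proof}

We recall what we need from Pesin theory \cite{Pesin77,BP07}, for a smooth diffeomorphism preserving a volume. The entropy is the integral of the sum of the positive exponents. The stable and unstable laminations are absolutely continuous. The set where no exponent vanishes is, up to a null set, a countable union of ergodic components of positive volume. Each of them splits into finitely many cyclically permuted pieces, on which the return map is Bernoulli.

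\begin{proof}[End of the proof of Theorem \ref{t:main}]
We identify $X$ with $X\times\{0\}$ and set
\[
G:=(K^*\cap X)\setminus\big(F^{-k_0}(E^+)\cup F^{k_0}(E^-)\big).
\]
Outside $E^+$ we have $d(0,m)\ge t_m-\epsilon m-1$ for all $m$. So the top Lyapunov exponent of $f_N$ is at least $(T-p\epsilon)\log M\geq(1-\epsilon)\alpha\log N$ on $G$. The other exponent is its opposite, since $f_N$ preserves $\Omega$.

For $y\in G$, Lemma \ref{l:tube} applies at $y_{k_0}$ with every large $m$. Step 2 in the proof of Proposition \ref{p:indep} gives vertical graphs of radius $c_K$ through $y$. A limit of these graphs as $m\to\infty$ is exponentially contracted, so it lies in the stable manifold of $y$. In the same way, the unstable manifold of $y$ contains a horizontal graph of radius $c_K$. Consider the bidiscs $\mathcal B\subset X$ from that proof, which do not depend on $M$. The stable disc of any point of $G\cap\mathcal B$ crosses transversally the unstable disc of any other. By Hopf's argument and absolute continuity, $G\cap\mathcal B$ is contained, up to a null set, in one ergodic component of $f_N^q$, for every $q\ge1$.

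By Lemma \ref{l:chain}, $\vol(K^*\cap\mathcal B)$ has a limit as $M\to\infty$. We discard the bidiscs for which this limit is $0$. By both parts of that lemma, there is an integer $j$ such that, for any two remaining bidiscs and for $j'\in\{j,j+1\}$, the volume of
\[
(K^*\cap\mathcal B_1)\cap f_N^{-j'}(K^*\cap\mathcal B_2)
\]
has a positive limit. By Proposition \ref{p:small}, the same is true with $G$ in place of $K^*$. So, for $N$ large, all the remaining sets $G\cap\mathcal B$ lie in a single ergodic component $\Lambda_N$. Each of them lies in one cyclic piece of $\Lambda_N$ and returns to itself at the times $j$ and $j+1$. Hence there is only one piece, and (ii) holds.

We have $\vol(\Lambda_N)\ge1-(4k_0+1)p\epsilon-o(1)$. There is at most one ergodic component of volume larger than $1/2$, so $\Lambda_N$ does not depend on the small number $\epsilon$. It follows that $\vol(\Lambda_N)\to1$, and that the top exponent on $\Lambda_N$ is at least $(\alpha-o(1))\log N$. By Lemma \ref{l:crude}, $\int\log\|Df_N\|\,d\vol\le\alpha\log N+O(1)$. This gives (i).

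Each exponent has real multiplicity $2$, so $h_{\vol}(f_N)\ge(2\alpha-o(1))\log N$. The action of the $n$-th power of a twist on $H^2(X,\R)$ has norm $O(n^2)$, and the topological entropy is the logarithm of the spectral radius on this space, see \cite{Cantat14}. Hence $h_{\rm top}(f_N)\le2\alpha\log N+O(1)$, and the ratio of the two entropies tends to $1$.

It remains to prove (iii). The surface $X$ is projective, as it has two distinct fibrations. By Katok's theorem \cite{Katok80}, the support of the hyperbolic measure $\vol|_{\Lambda_N}$ is contained in the closure of the set of saddle periodic points. An automorphism of positive entropy of a projective surface has finitely many periodic curves, and every saddle periodic point outside these curves belongs to $\supp\mu$, see \cite{Cantat14}. So (iii) holds after removing a null set from $\Lambda_N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:wehler}]
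Let $\iota_1,\iota_2,\iota_3$ be the involutions of the three double covers $X\to(\PP^1)^2$, where $\iota_j$ changes the $j$-th coordinate. They generate a free product, and $X$ contains no smooth rational curve, see \cite{Cantat01,FT23}. The maps $g:=\iota_2\iota_3$ and $h:=\iota_1\iota_3$ are twists along the first two projections to $\PP^1$.

These fibrations have irreducible fibres. By the Shioda--Tate formula, their Jacobian fibrations have Mordell--Weil rank $3-2=1$, see \cite[Chapter 11]{Huybrechts16}. An isotrivial fibration has no nodal fibre. If one of ours were isotrivial, its singular fibres would be cuspidal and its $j$-invariant would vanish. Its Mordell--Weil group would then be a module over $\Z[e^{2i\pi/3}]$, hence of even rank, a contradiction.

So Theorem \ref{t:main} applies to the maps \eqref{e:example}. They are not Kummer examples, because a K3 surface obtained from a quotient of a torus contains smooth rational curves. By \cite{CDup,FT21}, their measures of maximal entropy are singular.
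\end{proof}

\begin{remark}
Condition (ii) of Definition \ref{d:admissible} is used only in \eqref{e:chiral}. Our proof does not cover the maps $h^N\circ g^N$, for which the two sequences of scales can match, nor a fixed short word such as $\iota_1\iota_2\iota_3$. We do not know whether $\Lambda_N$ has full volume, and we obtain no rate for the mixing on $\Lambda_N$.
\end{remark}

\end{document}
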